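\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}

\title{Collapsing Calabi-Yau fibrations around arbitrary singular fibres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{eg}[thm]{Example}
\newtheorem{Setting}[thm]{Setting}
\newtheorem*{rmk}{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\norm}[1]{\left\lVert#1\right\rVert}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\gr}{gr}

\begin{document}
\maketitle

\begin{abstract}
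For Calabi-Yau metrics collapsing along a fibration over a Riemann surface, we determine the Gromov-Hausdorff limit at the length scale of the fibres, around a singular fibre of any type and in any dimension. At finite Weil-Petersson distance, the limit is a complete quasi-projective Calabi-Yau variety, which we construct algebraically from the singular fibre. At infinite distance, it is a finite quotient of the product of a flat cone with the collapsed limit of the nearby fibres.
\end{abstract}

\section{Introduction}

When the K\"ahler class of a fibred Calabi-Yau manifold approaches a class from the base, the Ricci-flat metrics shrink the fibres. This paper identifies what one sees after magnifying a singular fibre back to unit size. We work throughout in the following situation.

\begin{Setting}\label{Setting}
The projective manifold $X$ has dimension $n\geq 2$, and its canonical bundle is trivialised by a holomorphic form $\Omega$. It carries an ample line bundle $L$, a K\"ahler metric $\omega_X\in 2\pi c_1(L)$, and a surjective holomorphic map $\pi:X\to Y$ with connected fibres $X_y$, where $(Y,\omega_Y)$ is a Riemann surface of area one. We write $\tilde\omega_t$ for the Calabi-Yau metric in the class of $t\omega_X+\pi^*\omega_Y$, and $\omega_y$ for the Calabi-Yau metric on a smooth fibre $X_y$ in the class of $\omega_X$. We fix a fibre $X_0$, a point $P\in X_0$, and a regular function $y$ with divisor $[0]$ on an affine neighbourhood $Y^\circ$ of $0$. \emph{Nothing is assumed about the singularities of $X_0$}, which may be reducible or nonreduced.
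\end{Setting}

The answer is governed by two invariants. On a log resolution of $(X,X_0)$, write the pullback of $X_0$ as $\sum k_iE_i$ and the divisor of $\Omega$ as $\sum (a_i-1)E_i$. The log canonical threshold is
\[
c=\min_i a_i/k_i\in (0,1].
\]
Let $m+1$ be the largest number of divisors $E_i$ which achieve this minimum and have a common point. Thus $m$ is the dimension of the essential skeleton. The fibre $X_0$ lies at \textbf{finite distance} for the Weil-Petersson metric if $m=0$, and at \textbf{infinite distance} if $m\geq 1$ \cite{Wang}\cite{BJ}.

\begin{eg}
A normal fibre with canonical singularities has $c=1$ and $m=0$. Kodaira's fibres of finite monodromy have $m=0$ and $c\in\{\frac56,\frac34,\frac23,\frac12,\frac13,\frac14,\frac16\}$. For $b\geq1$ the fibres $I_b$ and $I_b^*$ have $m=1$, with $c=1$ and $c=\frac12$ respectively.
\end{eg}

Away from the singular fibres, $\tilde\omega_t$ is understood to all orders \cite{To}\cite{TWY}\cite{HT}. The unscaled Gromov-Hausdorff limit is also known, over bases of any dimension \cite{STZ}\cite{Sz}. Much less is known near the singular fibres. Gluing constructions cover elliptic K3 surfaces \cite{GW}\cite{CVZ} and Lefschetz K3 fibrations on 3-folds \cite{Ligluing}. In general dimension, Y.~Li \cite{Li1}\cite{Li2} treated fibres with \emph{canonical} singularities. He proved a uniform fibre diameter bound for $t^{-1}\tilde\omega_t$ (see also \cite[Thm. 11.1]{GPSS}), and deduced that the pointed limit is the product $X_0\times\C$, provided $X_0^{reg}$ has no holomorphic vector fields. For worse singularities the limit need not be a product, and the length scale $t^{1/2}$ need not be the right one.

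Our two theorems together cover all singular fibres. Suppose first that $m=0$. Since the essential skeleton is connected \cite{MN}, exactly one divisor $E=E_i$ computes $c$. The order of vanishing along $E$ filters the ring $\mathcal R=\bigoplus_{j\geq 0} H^0(\pi^{-1}(Y^\circ),L^j)$, and we set
\[
Z=\Proj (\gr_E \mathcal R),
\]
where $\Proj$ refers to the grading by $j$. Let $L_Z$ be the tautological polarisation, and let $u$ be the function on $Z$ given by the initial form of $y$.

\begin{thm}[Finite distance]\label{finitethm}
In setting \ref{Setting}, assume $m=0$.
\begin{enumerate}
\item $Z$ is a normal quasi-projective variety with canonical singularities and trivial canonical bundle. The map $u:Z\to\C$ is projective, and its fibres over $\C^*$ are mutually isomorphic.
\item Let $\Omega_Z$ be the holomorphic volume form of section \ref{modelsection}. There is a unique K\"ahler metric $\omega_Z$ on $Z^{reg}$, in the class $2\pi c_1(L_Z)$ and with bounded potentials over each disc in $\C$, such that
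\begin{equation}\label{characterisation}
\omega_Z^n=i^{n^2}\Omega_Z\wedge\overline{\Omega}_Z,\qquad \sup_{Z^{reg}}\ (1+|u|)^{c-1}|du|_{\omega_Z}<\infty .
\end{equation}
Its metric completion is homeomorphic to $Z$, and has quadratic volume growth.
\item As $t\to0$, the spaces $(X,t^{-1}\tilde\omega_t,P)$ converge to $(Z,\omega_Z)$ in the pointed Gromov-Hausdorff sense, and smoothly over $Z^{reg}$.
\end{enumerate}
\end{thm}

\begin{eg}
If $X_0$ has canonical singularities, then $E$ is its strict transform, $Z=X_0\times\C$, and the product metric satisfies (\ref{characterisation}). This gives Li's theorem for polarised classes, without the hypothesis on vector fields.

For an example of a different kind, let $f(x_1,\ldots,x_n)$ be a form of degree $n+1$ with an isolated singularity, and take
\[
X=\{f+yG_1+y^2G_2=0\}\subset \PP^n\times\PP^1
\]
for general forms $G_i(x_0,\ldots,x_n)$ of degree $n+1$. The fibre $X_0$ is a cone, $E$ is obtained by blowing up its vertex, and $c=\frac{n}{n+1}$. The limit is a smooth complete Calabi-Yau metric on $Z=\{f+ux_0^{n+1}=0\}\subset\PP^n\times\C$. The spaces $Z$ are thus higher dimensional counterparts of the isotrivial ALG spaces in \cite{Hein}\cite{CVZ}.
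\end{eg}

When $m\geq1$, the diameter of $(X_y,\omega_y)$ is comparable to $|\log|y||^{1/2}$ \cite{LT}. After rescaling, the fibres therefore subconverge to a compact space of positive diameter. Write $\C_\gamma$ for the flat two-dimensional cone of angle $2\pi\gamma$.

\begin{thm}[Infinite distance]\label{infinitethm}
In setting \ref{Setting}, assume $m\geq1$, and put $y_t=(t|\log t|^{1-m})^{1/(2c)}$. Take a sequence $t\to0$ along which $(X_{y_t},|\log t|^{-1}\omega_{y_t})$ converges to a metric space $B$. Then every pointed Gromov-Hausdorff subsequential limit of $(X,(t|\log t|)^{-1}\tilde\omega_t,P)$ is isometric to
\[
(\C_{Nc}\times B)/\Z_N\qquad\text{for some integer } 1\leq N\leq 1/c .
\]
The generator of $\Z_N$ rotates the cone through the angle $2\pi c$, and acts on $B$ by an isometry of order $N$. In particular the limit is $\C_c\times B$ whenever $c>\frac12$.
\end{thm}

\begin{rmk}
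The contrast between the two cases is worth noting. At finite distance, the limit resolves the cone point of the base by a Calabi-Yau space which is in general not locally a product. At infinite distance this never happens at the scale of the fibres, however bad $X_0$ may be. For $I_b$ and $I_b^*$ the limits are the familiar $\C\times S^1$ and $(\C\times S^1)/\Z_2$.
\end{rmk}

\begin{rmk}
The space $B$ depends only on the polarised degeneration of the fibres, and its structure is the subject of the Kontsevich-Soibelman conjecture \cite{KS} (see \cite{LiSYZ} for recent progress). For maximally degenerate K3 fibres, it is a 2-sphere with a singular real Monge-Amp\`ere metric \cite{OO}. We neither use nor prove any structure theorem for $B$. We also do not address the smaller scales at which further bubbles may form.
\end{rmk}

The proofs rest on a \textbf{distortion estimate} (Prop. \ref{distortion}). We cut off the semi-Ricci-flat form to obtain a semipositive form on the total space, and pair it with the Calabi-Yau metric. The result is essentially cohomological, and it bounds the deviation of $t^{-1}\tilde\omega_t|_{X_y}$ from $\omega_y$, integrated over the base. An induction on scales, which combines this with Bishop-Gromov comparison in the spirit of \cite{Li2}, gives the sharp gradient bound for $\pi$. At finite distance this yields uniform potential estimates on an algebraic degeneration of $X$ to $Z$, and the limit is unique because $\C$ is parabolic. At infinite distance the total distortion is negligible compared with the volume, and we build the product structure out of eigenfunctions on the fibres.

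\section{Distortion and diameter estimates}

\subsection{Basic setup}

We write $\omega=t^{-1}\tilde\omega_t$, $dd^c=i\partial\bar\partial$, $\Delta=\Tr_\omega dd^c$ and $|dy|^2=\Tr_\omega(idy\wedge d\bar y)$. Constants $C$ are independent of $t$, which is always small. Distances are measured in $X$ unless a fibre metric is specified.

Put $V=\int_{X_y}\omega_X^{n-1}$, and let $\mu_y=V^{-1}\omega_y^{n-1}$ be the Calabi-Yau probability measure on a smooth fibre. We use the measure $\vol=(nV)^{-1}\omega^n$ on $X$, and regard its pushforward $\eta_t$ as a K\"ahler metric on the base. Since $\vol$ is a constant multiple of $i^{n^2}\Omega\wedge\overline\Omega$, it disintegrates as $\eta_t\otimes\mu_y$. The squared norm of $d\pi$ is $h=\Tr_\omega\pi^*\eta_t$. From $n\pi^*\eta_t\wedge\omega^{n-1}=h\omega^n$ we get
\begin{equation}\label{hdefinition}
\omega^{n-1}|_{X_y}=Vh\mu_y,\qquad \int_{X_y}h\,d\mu_y=1 .
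\end{equation}
Over a disc around $0$ write $\omega=\omega_X+dd^c\Phi$. Over the punctured disc, let $\omega_{SRF}=\omega_X+dd^c\psi$ be the semi-Ricci-flat form. It restricts to $\omega_y$ on each fibre, and we normalise it by
\begin{equation}\label{normalisation}
\sum_{j=0}^{n-1}\int_{X_y}\psi\,\omega_y^j\wedge\omega_X^{n-1-j}=0 .
\end{equation}
Let $D(y)$ be the diameter of $(X_y,\omega_y)$, and let $w(y)\,idy\wedge d\bar y$ be the Weil-Petersson form, which is the Ricci form of $\eta_t$. We shall use the following known facts.

\begin{prop}\label{background}
In setting \ref{Setting}, for $y\neq 0$ in a small disc:
\begin{enumerate}
\item \cite{To} We have $|dy|^2\leq Ct$. For $y$ in a fixed compact subset of the punctured disc, $\osc_{X_y}\Phi\leq C$.
\item \cite{BJ} As $y\to0$, uniformly in $t$,
\[
\eta_t=(1+o(1))\,\alpha_t|y|^{2c-2}|\log|y||^m\,idy\wedge d\bar y ,
\]
for constants $\alpha_t$ such that $t\alpha_t$ has a positive limit.
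\item \cite{LiSkoda} We have $\osc_{X_y}\psi\leq C|\log|y||$.
\item If $m=0$ then $D(y)\leq C$ \cite{RZ}\cite{Takayama}. If $m\geq 1$ then $D(y)^2$ is comparable to $|\log|y||$ \cite{LT}.
\item We have $w(y)\leq C|y|^{-2}|\log|y||^{-2}$, by the Schwarz lemma for period maps \cite{GS}.
\end{enumerate}
\end{prop}

We also need two standard inequalities for complete manifolds with $\mathrm{Ric}\geq0$. The \emph{mean value inequality} \cite{LS} bounds a nonnegative subharmonic function at the centre of a ball by a dimensional constant times its average. The \emph{segment inequality} \cite{CC} says that for $f\geq0$, the average over $x,x'\in B_r$ of the integral of $f$ along a minimal geodesic from $x$ to $x'$ is at most $Cr$ times the average of $f$ on $B_{2r}$.

The relevant scales are
\[
r(\sigma)=\big(\alpha_t\sigma^{2c}|\log\sigma|^m\big)^{1/2},\qquad
(\ell,\kappa)=\begin{cases}(1,\,1), & m=0,\\ (|\log t|^{1/2},\,\log|\log t|), & m\geq1.\end{cases}
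\]
Fix $\sigma_0$ so small that Prop. \ref{background} applies on $|y|\leq2\sigma_0$, and $\sigma^{-c/2}r(\sigma)$ increases there. For the metric $\eta_t$, the disc $\{|y|\leq\sigma\}$ has diameter comparable to $r(\sigma)$ and area comparable to $r(\sigma)^2$. Define $\rho\in(0,\sigma_0)$ by $r(\rho)=\ell$. Then $\rho^{2c}$ is comparable to $t\ell^2|\log t|^{-m}$, so that $\rho\gg t^{1/c}$, and $D(y)\leq C\ell$ whenever $t^{1/c}\leq|y|\leq\sigma_0$.

\subsection{The distortion estimate}

Let $v$ and $\xi$ be the $(1,0)$-lifts of $\partial_y$ which are orthogonal to the fibres with respect to $\omega_{SRF}$ and $\omega$. Note $|\xi|_\omega=|dy|^{-1}$. Define the geodesic curvature $q$ by $\omega_{SRF}^n=nq\,idy\wedge d\bar y\wedge\omega_{SRF}^{n-1}$, and let $\bar q=\int_{X_y} q\,d\mu_y$. The next lemma is due to Braun, Choi and Schumacher \cite{BCS}.

\begin{lem}\label{qbound}
We have $\bar q\geq0$ and $q-\bar q\geq-CD(y)^2w(y)$.
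\end{lem}

\begin{proof}
Applying $dd^c$ to (\ref{normalisation}) gives $\pi_*\omega_{SRF}^n=\pi_*\omega_X^n\geq0$, whence $\bar q\geq0$. Schumacher's formula \cite{Schumacher}\cite{BCS} reads
\begin{equation}\label{schumacher}
-\Delta_{\omega_y}q=|\bar\partial v|^2_{\omega_y}-w,\qquad\text{so that}\quad w=\int_{X_y}|\bar\partial v|^2d\mu_y .
\end{equation}
The mean zero Green function of $(X_y,\omega_y,\mu_y)$ is bounded below by $-CD(y)^2$, because $\omega_y$ is Ricci-flat \cite{BM}. Green's formula gives the claim.
\end{proof}

Let $\lambda_1,\ldots,\lambda_{n-1}$ be the eigenvalues of $\omega|_{X_y}$ with respect to $\omega_y$. We define the \textbf{distortion} $\delta\geq0$ by
\[
\delta^2=\sum_i(\lambda_i+\lambda_i^{-1}-2)+|dy|^2\,|\xi-v|^2_{\omega_y}.
\]
Observe that $\lambda_i^{\pm1/2}\leq1+\delta$, and that $h=\prod\lambda_i$.

\begin{prop}\label{distortion}
The distortion satisfies
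\[
\int_{\{t^{1/c}\leq|y|\leq\sigma_0\}}\delta^2\,d\vol\leq C\kappa .
\]
\end{prop}

The domain of integration has volume of order $t^{-1}$, so this is a strong constraint.

\begin{proof}
We first construct a semipositive comparison form. Let $\tau=-\log|y|$. Put $g=-C\log\tau$ if $m=0$, and $g=C\tau\log\tau$ if $m\geq1$. Since $\partial_y\partial_{\bar y}g=g''(\tau)/(4|y|^2)$, Lemma \ref{qbound} and items 4 and 5 of Prop. \ref{background} show that $\omega_{SRF}+dd^cg\geq0$ for $C$ large.

Let $\tau_0=|\log t|/c$. By (\ref{normalisation}) the function $\psi$ vanishes somewhere on each fibre. Item 3 then gives $|\psi+g|\leq\kappa'\tau$ for $\tau\leq5\tau_0$, where $\kappa'=C\kappa\geq 1$. Consider the regularised maximum
\[
\phi=\widetilde{\max}\,(\psi+g-2\kappa'\tau,\ -4\kappa'\tau_0).
\]
It equals the first entry for $\tau\leq\tau_0$, and the second entry for $\tau$ near $5\tau_0$, so we can extend it by this constant across $X_0$. The form $\chi=\omega_X+dd^c\phi$ is smooth and semipositive on $\{|y|<2\sigma_0\}$. On $\{|y|\geq t^{1/c}\}$ it differs from $\omega_{SRF}$ by a form pulled back from the base.

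Next we compute its pairing with $\omega$. Fix a cutoff function $\zeta(y)$ supported in $|y|<2\sigma_0$ and equal to one on $|y|\leq\sigma_0$. Along the path $\omega_s=\omega_X+s\,dd^c\Phi$,
\[
\frac{d}{ds}\Big(\omega_X\wedge\omega_s^{n-1}-\frac{n-1}{n}\omega_s^n\Big)=-(n-1)s\,(dd^c\Phi)^2\wedge\omega_s^{n-2}.
\]
Integration by parts gives
\[
\int\zeta\,(dd^c\Phi)^2\wedge\omega_s^{n-2}=\int_Ydd^c\zeta\int_{X_y}\Phi\,(\omega-\omega_X)\wedge\omega_s^{n-2}.
\]
The inner integral is at most $V\osc_{X_y}\Phi$ in absolute value, which is bounded on the support of $d\zeta$. Moreover $|\phi|\leq C\kappa$ on this support, so
\[
\int\zeta\,(\chi-\omega_X)\wedge\omega^{n-1}=\int\phi\,dd^c\zeta\wedge\omega^{n-1}\leq C\kappa .
\]
Altogether,
\begin{equation}\label{pairing}
V\int\zeta\,\big(\Tr_\omega\chi-(n-1)\big)\,d\vol=\int\zeta\Big(\chi\wedge\omega^{n-1}-\frac{n-1}{n}\omega^n\Big)\leq C\kappa .
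\end{equation}

The region $\{|y|\leq t^{1/c}\}$ has volume $o(1)$, and $\Tr_\omega\chi\geq0$ there, so its contribution to (\ref{pairing}) is bounded below. On the remaining region we split the trace into its vertical and horizontal parts. As $v$ is $\chi$-orthogonal to the fibres and $\chi\geq0$,
\[
\Tr_\omega\chi\geq\sum_i\lambda_i^{-1}+|dy|^2|\xi-v|_{\omega_y}^2 .
\]
Since $\omega|_{X_y}$ is cohomologous to $\omega_y$, we have $\int\sum\lambda_i\,d\mu_y=n-1$. Hence
\[
\int_{X_y}\big(\Tr_\omega\chi-(n-1)\big)d\mu_y\geq\int_{X_y}\delta^2d\mu_y ,
\]
and the claim follows from (\ref{pairing}).
\end{proof}

\subsection{Gradient and diameter bounds}

The following two averaged distance bounds need no pointwise information about $\omega$.

\begin{lem}\label{averaged}
Over the punctured disc:
\begin{enumerate}
\item $\int_{X_y\times X_y}d_\omega(x,x')\,d\mu_y\,d\mu_y\leq CD(y)$.
\item If $F$ is $1$-Lipschitz on $(X,\omega)$, then $\bar F(y)=\int_{X_y}Fh\,d\mu_y$ is $1$-Lipschitz for $\eta_t$.
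\end{enumerate}
\end{lem}

\begin{proof}
The $\omega$-length of an $\omega_y$-geodesic is at most the integral of $(\sum\lambda_i)^{1/2}$ along it. This function has $\mu_y$-average at most $\sqrt{n-1}$, so item 1 is the segment inequality on $(X_y,\omega_y)$.

The $\omega$-horizontal transport between fibres is symplectic, hence preserves $h\mu_y$. The horizontal lift of an $\eta_t$-unit vector has length $h^{-1/2}$. Thus $|d\bar F|\leq\int h^{1/2}d\mu_y\leq1$ by (\ref{hdefinition}).
\end{proof}

\begin{prop}\label{gradientbound}
For $\rho\leq\sigma\leq\sigma_0$,
\[
H(\sigma):=\frac{r(\sigma)^2}{\sigma^2}\sup_{|y|\leq\sigma}|dy|^2\leq C .
\]
If $\sigma\leq\sigma_0/4$ and $r(\sigma)/\ell$ is large enough, then $\{|y|\leq\sigma\}\subset X$ has diameter at most $Cr(\sigma)$.
\end{prop}

\begin{proof}
We claim that there is a constant $C_0$, and for each $K\geq1$ a constant $\Lambda(K)$, such that for $\sigma\leq\sigma_0/4$,
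\begin{equation}\label{inductionstep}
H(4\sigma)\leq K\ \text{ and }\ r(\sigma)\geq\Lambda(K)\ell\quad\Longrightarrow\quad H(\sigma)\leq C_0 .
\end{equation}
In the proof of this claim, the constants $C,C_1$ are \emph{independent of $K$}. Write $r=r(\sigma)$, and consider the subsets
\[
A=\{\sigma/4\leq|y|\leq4\sigma\},\qquad \Sigma=\{|y|=\sigma\}
\]
of $X$. The volume of $A$ is comparable to $r^2$. On $A$ the function $h$ is comparable to $r^2\sigma^{-2}|dy|^2$, so $h\leq CK$. The gradient bound on $y$ also gives $\epsilon=\epsilon(K)\in(0,1)$ such that $B(Q,\epsilon r)\subset A$ for all $Q\in\Sigma$.

By item 1 of Lemma \ref{averaged}, there is a point $P_0\in X_\sigma$ for which $F=d_\omega(P_0,\cdot)$ has $\mu_\sigma$-average at most $C\ell$. Then $\bar F(\sigma)\leq CK\ell$. By item 2, for $\Lambda(K)$ large we get $\bar F\leq C_1r$ on $\pi(A)$, with $C_1\geq1$. Item 1 further gives $\int|F-\bar F(y)|d\mu_y\leq CK\ell$ on every fibre in $A$. By Chebyshev's inequality,
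\begin{equation}\label{smalltail}
\vol\big(A\setminus B(P_0,2C_1r)\big)\leq CK\ell r .
\end{equation}
In particular $\vol B(P_0,2C_1r)\geq C^{-1}r^2$ for $\Lambda(K)$ large. Bishop-Gromov comparison now implies
\begin{equation}\label{smallballs}
\vol B(Q,\epsilon r)\geq C^{-1}\epsilon^{2n}r^2\qquad\text{if } d_\omega(P_0,Q)\leq3C_1r .
\end{equation}
A point $Q\in\Sigma$ at distance exactly $3C_1r$ from $P_0$ would make (\ref{smalltail}) and (\ref{smallballs}) contradictory, once $\Lambda(K)$ is large. As $\Sigma$ is connected and contains $P_0$, we conclude $\Sigma\subset B(P_0,3C_1r)$. Thus (\ref{smallballs}) holds for every $Q\in\Sigma$.

By the Bochner formula $|dy|^2$ is subharmonic, so its maximum over $\{|y|\leq\sigma\}$ is attained at some $Q\in\Sigma$. We have $h\leq4^{n-1}$ wherever $\delta\leq1$, and Prop. \ref{distortion} gives $\vol(A\cap\{\delta>1\})\leq C\kappa\leq C\ell^2$. The mean value inequality yields
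\[
H(\sigma)\leq \frac{C}{\vol B(Q,\epsilon r)}\int_{B(Q,\epsilon r)}h\,d\vol\leq C+\frac{CK\ell^2}{\epsilon^{2n}r^2}.
\]
This proves (\ref{inductionstep}).

Item 1 of Prop. \ref{background} bounds $H(\sigma_0)$ uniformly in $t$. Fix $K$ larger than this bound and than $C_0$, and apply (\ref{inductionstep}) to $\sigma=4^{-j}\sigma_0$ for as long as $r(\sigma)\geq\Lambda(K)\ell$. Every $\sigma\in[\rho,\sigma_0]$ lies below one of these radii by a bounded factor, so $H(\sigma)\leq C$.

For the diameter we use the argument of Calabi and Yau for linear volume growth. We now know that when $r/\ell$ is large, $\Sigma$ lies in a ball $B(P_0,r_1)$ of volume at least $C^{-1}r^2$, where $r_1=3C_1r$. Suppose $Q\in\{|y|\leq\sigma\}$ has distance $d>3r_1$ from $P_0$. The ball $B(Q,d-r_1)$ misses $\Sigma$, so it lies in $\{|y|<\sigma\}$ and has volume at most $Cr^2$. By Bishop-Gromov,
\[
C^{-1}r^2\leq\vol B(Q,d+r_1)-\vol B(Q,d-r_1)\leq C\,\frac{r_1}{d}\,r^2 .
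\]
Hence $d\leq Cr$.
\end{proof}

\emph{From now on $X$ is equipped with the metric $\ell^{-2}\omega$ and the measure $\ell^{-2}\vol$.} This changes nothing when $m=0$. Put
\[
u=y/\rho,\qquad U_R=\{|u|\leq R\}\subset X,\qquad \eta_c=|u|^{2c-2}\,idu\wedge d\bar u .
\]
The metric $\eta_c$ is that of the cone $\C_c$. By Prop. \ref{background}, $\ell^{-2}\eta_t\to\eta_c$ locally uniformly on $\C^*$, and in $L^1_{loc}(\C)$. Since $r(R\rho)/\ell\to R^c$, Prop. \ref{gradientbound} gives:

\begin{cor}\label{scaledbounds}
For $R$ large, and $t$ small depending on $R$,
\[
\sup_{U_R}|du|\leq CR^{1-c},\qquad B(P,C^{-1}R^c)\subset U_R\subset B(P,CR^c),
\]
and the measure of $U_R$ is comparable to $R^{2c}$.
\end{cor}

\subsection{Geometric convexity}

In both cases we will need to rule out shortcuts through a bad set. The following lemma plays the part of the convexity argument in \cite[section 2.5]{Li2}.

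\begin{lem}\label{convexity}
Given $R$ there is $R'$, and given also $\epsilon>0$ there is $\epsilon'>0$, with the following property for small $t$. Let $A_1,A_2\subset U_R$ have measure at least $\epsilon$. Let $\zeta$ be a Lipschitz function on $U_{R'}$ with $\zeta\geq\frac34$ on $A_1$ and $\int_{U_{R'}}|\nabla\zeta|^2\leq\epsilon'$. Then some minimal geodesic from a point of $A_1$ to a point of $A_2$ stays in $U_{R'}\cap\{\zeta\geq\frac12\}$.
\end{lem}

\begin{proof}
By Cor. \ref{scaledbounds}, $U_R$ lies in a ball of bounded radius and measure, whose double lies in some $U_{R'}$. The segment inequality for $|\nabla\zeta|$ provides a minimal geodesic between $A_1$ and $A_2$ along which $\int|\nabla\zeta|\leq C(R)\epsilon^{-2}\sqrt{\epsilon'}\leq\frac14$.
\end{proof}

\section{Fibres at finite distance}

In this section $m=0$, and we prove Theorem \ref{finitethm}.

\subsection{The algebraic model}\label{modelsection}

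We degenerate $X^\circ=\pi^{-1}(Y^\circ)$ to $Z$. The construction resembles that of special test configurations for Fano varieties \cite{LX}. Let $k=\ord_E(y)$, and let $a=ck$ be the log discrepancy of $E$. The surface
\[
S=\{y=s^ku\}\subset Y^\circ\times\C^2_{s,u}
\]
is smooth, with coordinates $(s,u)$ near $\{s=0\}$, and $\{s\neq0\}=Y^\circ\times\C^*$. Consider the rational form $\Theta=s^{-a-1}ds\wedge\Omega$ on $X^\circ\times\C$.

\begin{prop}\label{model}
There is a normal variety $\mathcal Z$, projective over $S$, with a relatively ample $\mathbb Q$-line bundle $\mathcal L$, such that:
\begin{enumerate}
\item Over $\{s\neq0\}$, the pair $(\mathcal Z,\mathcal L)$ is $(X^\circ\times\C^*,L)$.
\item The action $\lambda\cdot(s,u)=(\lambda s,\lambda^{-k}u)$ of $\C^*$ lifts to $(\mathcal Z,\mathcal L)$.
\item The divisor $\{s=0\}$ is $Z$. It is normal with canonical singularities, and the residue of $\Theta$ trivialises $K_Z$.
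\end{enumerate}
\end{prop}

\begin{proof}
Let $\mathcal E$ be the divisor over $X^\circ\times\C$ obtained by blowing up $E\times\{0\}$. Its valuation is
\begin{equation}\label{valuation}
\ord_{\mathcal E}\Big(\sum f_ps^p\Big)=\min_p\,(\ord_Ef_p+p).
\end{equation}
We have $\ord_{\mathcal E}s=1$, and $u$ restricts to a nonconstant function on $\mathcal E$. So $\mathcal E$ dominates the curve $\{s=0\}\subset S$.

Let $G$ be any prime divisor over $X^\circ\times\C$ with $\ord_Gs>0$ and $\ord_Gu\geq0$, and let $A(G)$ be its log discrepancy. Then
\[
e_G:=1+\ord_G\Theta=\big(A(G)-c\ord_Gy-\ord_Gs\big)+c\ord_Gu .
\]
The bracket is the log discrepancy of $G$ for the log canonical pair $(X^\circ\times\C,\ cX_0\times\C+X^\circ\times\{0\})$. It vanishes only if $G$ is monomial with respect to $E\times\C$ and $\{s=0\}$. If also $\ord_Gu=0$, the two weights are equal. Therefore
\begin{equation}\label{discrepancies}
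e_G\geq0,\qquad\text{with equality if and only if } G=\mathcal E .
\end{equation}

Choose a smooth variety $\mathcal W$, projective over $S$ and equal to $X^\circ\times\C^*$ over $\{s\neq0\}$, on which the reduced divisor $\Gamma=\{s=0\}$ has simple normal crossings and contains $\mathcal E$. Then $K_{\mathcal W}+\Gamma\sim\sum_{G\subset\Gamma}e_GG$. This divisor is effective, lies over $\{s=0\}$, and omits a component dominating $\{s=0\}$; that is, it is very exceptional over $S$. By \cite[Thm. 1.8]{Birkar}, a $(K_{\mathcal W}+\Gamma)$-MMP over $S$ with ample scaling terminates, and contracts it. The program changes nothing over $\{s\neq 0\}$. It produces a $\mathbb Q$-factorial klt model $\mathcal Z'$, on which $\operatorname{div}(s)=\mathcal E$ and $K_{\mathcal Z'}\sim0$.

Extend $L$ to a divisor class $L'$ on $\mathcal Z'$, agreeing with the pullback of $L$ at the generic point of $\mathcal E$. It is big over the affine surface $S$. By \cite[Thm. 1.2]{BCHM}, applied to a small multiple of an effective representative, its section ring is finitely generated. Let $(\mathcal Z,\mathcal L)$ be its ample model. The map $\mathcal Z'\dashrightarrow\mathcal Z$ extracts no divisors, and is an isomorphism over $\{s\neq0\}$. Hence $\operatorname{div}(s)=\mathcal E$ on $\mathcal Z$ as well, and $\Theta$ trivialises $K_{\mathcal Z}+\mathcal E$. By (\ref{discrepancies}) the pair $(\mathcal Z,\mathcal E)$ is plt. By adjunction \cite[5.50, 5.51]{KM}, the Cartier divisor $\mathcal E$ is normal and klt with trivial canonical bundle, so its singularities are canonical.

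Finally, (\ref{valuation}) identifies the section ring of $L'$ with the Rees algebra $\bigoplus_{p\in\Z}s^{-p}\{f\in\mathcal R:\ord_Ef\geq p\}$. The grading by $p$ gives the $\C^*$-action, and the quotient by $s$ is $\gr_E\mathcal R$.
\end{proof}

This proves item 1 of Theorem \ref{finitethm}. By the $\C^*$-action, $Z\setminus\{u=0\}$ has the \'etale cover $Z_1\times\C^*$, where $Z_u$ denotes the fibre over $u$. So $Z_1$ is a projective Calabi-Yau variety with canonical singularities. Likewise $\mathcal Z\setminus\{u=0\}$ has the \'etale cover $\mathcal Z|_{u=1}\times\C^*$, and $\mathcal Z|_{u=1}$ is a polarised smoothing of $Z_1$ with trivial relative canonical bundle.

We identify $X^\circ$ with the slice of $\mathcal Z$ at $s=\rho^{1/k}$, so that the two meanings of $u$ agree. Since $\alpha_t s^{2a}=1$, the form $\omega^n$ is a multiple, independent of $t$, of $i^{n^2}s^{-2a}\Omega\wedge\overline\Omega$. We let $\Omega_Z$ be the corresponding multiple of the residue of $\Theta$. The map $s:\mathcal Z\to\C$ is a submersion along $Z^{reg}$, and there
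\begin{equation}\label{volumeconvergence}
\omega^n\to i^{n^2}\Omega_Z\wedge\overline\Omega_Z\quad\text{smoothly as } t\to0 .
\end{equation}

Embed $\mathcal Z\subset\PP^M\times S$ by a power $\mathcal L^j$, and let $\theta\in2\pi c_1(\mathcal L)$ be the pullback of $j^{-1}\omega_{FS}$. For polarised smoothings of Calabi-Yau varieties with canonical singularities, it is known \cite{RZ}\cite{DGG} that the Calabi-Yau potentials have bounded oscillation, and that the volume densities are bounded in $L^p$ for some $p>1$. Using the $\C^*$-action, we obtain for $u$ in any compact subset of $\C^*$,
\begin{equation}\label{familybounds}
\omega_y=\theta+dd^c\psi_y,\qquad\osc_{X_y}\psi_y\leq C,\qquad\norm{\mu_y/\theta^{n-1}}_{L^p(X_y,\theta^{n-1})}\leq C .
\end{equation}

\subsection{Pointwise estimates}

\begin{prop}\label{potentialbound}
For each large $R$ and small $t$, we can write $\omega=\theta+dd^c\varphi$ on $U_R$, with $|\varphi|\leq C(R)$. Moreover $\omega\geq C(R)^{-1}(\theta+idu\wedge d\bar u)$ on $U_{R/2}$.
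\end{prop}

\begin{proof}
Constants may now depend on $R$. Take any potential $\varphi$. On the fibres with $|u|=R$, Cor. \ref{scaledbounds} gives $h\leq C$. The metrics $\omega_y$ have uniform Sobolev and Poincar\'e constants, since $D(y)\leq C$. Yau's $C^0$-estimate for equation (\ref{hdefinition}), together with (\ref{familybounds}), gives $\osc_{X_y}\varphi\leq C$ on these fibres. After subtracting a harmonic function of $u$, we have $|\varphi|\leq C$ on $\partial U_R$.

For the lower bound inside, note $\Delta\varphi\leq n$. Choose a point $Q$ at distance one from $U_R$. The function $d=d_\omega(Q,\cdot)$ lies between $1$ and $C$ on $U_R$. By Laplacian comparison, $\Delta d^{-2n}\geq C^{-1}$ there in the barrier sense. So $Cd^{-2n}-\varphi$ is subharmonic for large $C$, and $\varphi\geq-C$.

For the upper bound, observe that $Z_0$ has dimension $n-1$. Thus $n$ general sections of $\mathcal L^j$ have no common zero over a neighbourhood of $(s,u)=(0,0)$. After translating them by an element of $\C^*$, they have no common zero over $\{|u|\leq R\}$ for small $s$. They define $f:U_R\to\PP^{n-1}$, and
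\[
\omega=j^{-1}f^*\omega_{FS}+dd^c\varphi',\qquad|\varphi'-\varphi|\leq C .
\]
Each fibre of $f$ is compact, has positive dimension at every interior point of $U_R$, and $\varphi'$ is strictly plurisubharmonic on it. The maximum of $\varphi'$ on this fibre is therefore attained on $\partial U_R$. Hence $\varphi\leq C$.

Let $e=\Tr_\omega\theta$. The Chern-Lu inequality gives $\Delta\log e\geq-Ae$ for a fixed $A$. As $|du|\leq C$,
\[
\Delta\Big(\log e-(A+1)\varphi+2\log(R^2-|u|^2)\Big)\geq e-(A+1)n-\frac{C}{(R^2-|u|^2)^2}.
\]
The maximum principle bounds $e\,(R^2-|u|^2)^2$. Together with $|du|\leq C$, this is the lower bound on $\omega$.
\end{proof}

By (\ref{volumeconvergence}), $\omega$ is then uniformly equivalent to $\theta+idu\wedge d\bar u$ near any compact subset of $Z^{reg}$. Evans-Krylov theory bounds all its derivatives there. Thus any sequence $t\to0$ has a subsequence along which $\omega$ converges smoothly to a K\"ahler metric $\omega_Z$ on $Z^{reg}$. Over each disc, $\omega_Z-\theta$ is $dd^c$ of a bounded function. By Cor. \ref{scaledbounds}, $\omega_Z$ satisfies (\ref{characterisation}).

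\subsection{Uniqueness of the limiting metric}

\begin{prop}\label{uniqueness}
At most one metric has the properties in item 2 of Theorem \ref{finitethm}. Consequently $\omega\to\omega_Z$ in $C^\infty_{loc}(Z^{reg})$ as $t\to0$, without passing to a subsequence.
\end{prop}

\begin{proof}
Let $\omega_1,\omega_2$ be two such metrics. Fix a large $R$, and write $\omega_2=\omega_1+dd^c\varphi$ on $\{|u|<R\}$ with $\varphi$ bounded. We use Bedford-Taylor calculus on a resolution; the products of currents below put no mass on analytic subsets.

By $\C^*$-equivariance, the pushforward of $i^{n^2}\Omega_Z\wedge\overline\Omega_Z$ is a multiple of $\eta_c$. As in (\ref{hdefinition}), the density of $\omega_i^{n-1}|_{Z_u}$ with respect to the Calabi-Yau probability measure of $Z_u$ is then a constant times $|u|^{2c-2}|du|^2_{\omega_i}$. This is bounded for $|u|\geq1$ by (\ref{characterisation}). All these fibres are isomorphic to $Z_1$ as polarised varieties, so the $L^\infty$-estimate of \cite{EGZ} on $Z_1$ gives
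\[
\osc_{Z_u}\varphi\leq C\qquad(1\leq|u|<R),
\]
with $C$ \emph{independent of $R$}.

The closed positive current $T=\sum_{j=0}^{n-1}\omega_1^j\wedge\omega_2^{n-1-j}$ has mass $nV$ on each $Z_u$ with $u\neq0$, and $dd^c\varphi\wedge T=\omega_2^n-\omega_1^n=0$. Testing this equation against functions of $u$ shows that $(nV)^{-1}\int_{Z_u}\varphi\,T$ agrees almost everywhere with a harmonic function on the disc. After subtracting it, $|\varphi|\leq C$ on $1\leq|u|<R$.

Let $\zeta(u)$ be a logarithmic cutoff, equal to one for $|u|\leq\sqrt R$ and supported in $|u|<R$. Multiplying $dd^c\varphi\wedge T=0$ by $\zeta^2\varphi$ and integrating by parts,
\[
\int\zeta^2\,i\partial\varphi\wedge\bar\partial\varphi\wedge T\leq4\int\varphi^2\,i\partial\zeta\wedge\bar\partial\zeta\wedge T\leq C\int_\C i\partial\zeta\wedge\bar\partial\zeta\leq\frac{C}{\log R}.
\]
So $d\varphi\to0$ in $L^2_{loc}(Z^{reg})$ as $R\to\infty$. But $dd^c\varphi=\omega_2-\omega_1$ does not depend on $R$, hence it vanishes.
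\end{proof}

\subsection{The Gromov-Hausdorff limit}

\begin{proof}[Proof of Theorem \ref{finitethm}]
By Cor. \ref{scaledbounds} and Bishop-Gromov, $(X,\omega,P)$ is locally noncollapsed. Let $W$ be any pointed subsequential limit. We use local trivialisations of $\mathcal Z\to\C$ to regard compact subsets of $Z^{reg}$ as subsets of $X$.

\emph{The regular part is dense.} Given $R$ and $\epsilon$, there is a compact subset of $Z^{reg}$ which fills $U_R$ up to volume $\epsilon$ for small $t$. Indeed, the region where $|u|$ is small has small volume, because $\eta_t\to\eta_c$ in $L^1_{loc}$. On the other fibres, a small neighbourhood of the singular set of $Z$ has small $\theta$-volume, since $X_y$ and $Z_u^{reg}$ both have $\theta$-volume $V$. Its $\mu_y$-measure is then small by (\ref{familybounds}). By noncollapsing, large compact subsets of $Z^{reg}$ are arbitrarily dense in $U_R$.

\emph{Distances converge.} For $x,x'\in Z^{reg}$, smooth convergence gives $\limsup d_\omega(x,x')\leq d_{\omega_Z}(x,x')$. For the reverse inequality, fix a cutoff function $\zeta_0(u)$ equal to one on a large disc. Near its support, choose $\phi\leq0$ with logarithmic poles along the singular set of $Z$, and with $dd^c\phi\geq-C(\theta+idu\wedge d\bar u)\geq-C\omega_Z$. The functions $\zeta_j=\max(1+\phi/j,0)$ vanish near the singular set, and tend to one locally uniformly on $Z^{reg}$. Integrating $\Delta\zeta_j^2\geq|\nabla\zeta_j|^2-C/j$ against $\zeta_0$,
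\[
\int\zeta_0|\nabla\zeta_j|^2\omega_Z^n\leq\frac Cj+\int\zeta_j^2\,\Delta\zeta_0\,\omega_Z^n\ \longrightarrow\ nV\int_\C dd^c\zeta_0=0 .
\]
Transplant $\zeta_j$ to $X$ for a large fixed $j$. By Lemma \ref{convexity}, any prescribed small neighbourhoods of $x$ and $x'$ are joined by an $\omega$-minimal geodesic inside a fixed compact subset of $Z^{reg}$. Hence $d_\omega(x,x')\to d_{\omega_Z}(x,x')$. This shows that $W$ is the metric completion of $(Z^{reg},\omega_Z)$. Its volume growth is quadratic by Cor. \ref{scaledbounds}.

\emph{The completion is $Z$.} By Prop. \ref{potentialbound}, the inclusions $U_R\to\mathcal Z$ are uniformly Lipschitz. They converge to a continuous map $I:W\to Z$ extending the identity of $Z^{reg}$. It is proper by Cor. \ref{scaledbounds}, and therefore surjective.

To see that $I$ is injective we may use any sequence $t\to0$, since we now know that all give the same $W$. Choose $t^{-1}\in2\pi\Z$. Then $\omega$ is the curvature of a Hermitian line bundle on $X$. Over $U_R$ this bundle is isomorphic to $\mathcal L$, with a metric uniformly equivalent to the Fubini-Study one by Prop. \ref{potentialbound}. Let $x\neq x'$ in $W$. The peak sections of Donaldson and Sun (\cite[section 3]{DS1}; for pointed limits, \cite[section 2]{DS2}) converge to holomorphic sections $\sigma,\sigma'$ of some power of this bundle over $Z^{reg}\cap\{|u|<R\}$, for $R$ large. Their norms are bounded and extend continuously to $W$, and
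\[
|\sigma|(x)>|\sigma'|(x),\qquad|\sigma|(x')<|\sigma'|(x').
\]
After raising them to a power, they are sections of a line bundle on $Z$, and extend over the singular set by normality. The section $\sigma$ does not vanish at $I(x)$, so $\sigma'/\sigma$ is continuous there. Hence $I(x)\neq I(x')$.

Finally, the algebraic curve $s\mapsto(P,s)$ has a limit in $Z$ as $s\to0$, so the base points converge as well.
\end{proof}

\section{Fibres at infinite distance}

In this section $m\geq1$, so $\ell^2=|\log t|$, and we prove Theorem \ref{infinitethm}. The decisive point is that $\kappa/\ell^2\to0$. For $u$ in a compact subset of $\C^*$, Prop. \ref{distortion} and Cor. \ref{scaledbounds} therefore give, in the rescaled measure,
\begin{equation}\label{nodistortion}
\delta\to0\ \text{ in }L^2,\qquad h\leq C,\qquad h\to1\ \text{ in }L^2 .
\end{equation}

We equip the fibres with the Ricci-flat metrics $g_y=\ell^{-2}\omega_y$, which have bounded diameter, and with the measures $\mu_y$. We write $\nabla^y$ for the fibrewise gradient. Passing to a subsequence, $(X_\rho,g_\rho,\mu_\rho)$ converges in the measured Gromov-Hausdorff sense to a space $(B,d_B,\mu_B)$. Since $y_t$ is comparable to $\rho$, Prop. \ref{eigenfunctions} below shows that this is the space $B$ in the theorem. We may also assume that $X$ has a pointed measured limit $(W,d,\mm)$. By Cor. \ref{scaledbounds}, $u$ converges to a proper continuous map $u:W\to\C$ with $u_*\mm=\eta_c$. In particular $W^*=\{u\neq0\}$ is dense in $W$.

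Let $\widetilde C$ be the universal cover of the punctured cone $(\C^*,\eta_c)$. It is a flat surface with global coordinate $\log u$. Over bounded regions of the $\log u$ plane, we pull the fibration back to $\widetilde C$.

\subsection{Transport of eigenfunctions}

We need functions on $X$ which detect the intrinsic geometry of the fibres. Without curvature bounds, transporting a function along horizontal vector fields gives no control on its gradient. We use the spectral subspaces instead.

By spectral convergence \cite{CC3}, we may assume that an orthonormal eigenbasis of $X_\rho$ converges uniformly to an orthonormal eigenbasis $f_0,f_1,\ldots$ of $L^2(B)$. We recall that under $\mathrm{Ric}\geq0$ and a diameter bound, the $j$-th eigenvalue is bounded below by a positive power of $j$, and a normalised eigenfunction and its gradient are bounded by a polynomial in the eigenvalue, with uniform constants.

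Let $v_1,v_2$ be the $\omega_{SRF}$-horizontal lifts of the two real coordinate vector fields of $\log u$.

\begin{prop}\label{eigenfunctions}
For each $j$, over each disc $|\log u|\leq R$ and for small $t$, there is a smooth real function $F_j$ on the total space such that:
\begin{enumerate}
\item $F_j$ and $|\nabla^yF_j|$ are bounded uniformly in $t$.
\item $\norm{v_iF_j}_{L^2(\mu_y)}\to0$ uniformly over the disc, for $i=1,2$.
\item Any sequence of fibres over the disc, with $t\to0$, converges to $(B,d_B,\mu_B)$ in such a way that $F_j\to f_j$ uniformly for all $j$. For finite linear combinations, $|\nabla^y\sum a_jF_j|\to|\nabla\sum a_jf_j|$ strongly in $L^2$.
\end{enumerate}
\end{prop}

\begin{proof}
The flow of $v_i$ preserves $\omega_y$ and $\mu_y$. So differentiation along $v_i$ is a metric connection on the bundle of Hilbert spaces $L^2(X_y,\mu_y)$. The derivative $\dot g$ of $g_y$ along the flow is given by the Kodaira-Spencer form $\bar\partial v$. By (\ref{schumacher}) and Prop. \ref{background},
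\[
\norm{\dot g}_{L^2(\mu_y)}^2\leq C|y|^2w(y)\leq C|\log t|^{-2}.
\]
The derivative of the Dirichlet form is $\dot Q(F,F')=-\int\dot g(\nabla^yF,\nabla^yF')d\mu_y$. Evaluating it on eigenfunctions shows that, for each fixed $j$, the $j$-th eigenvalue changes by $o(1)$ over the disc. The eigenvalues which converge to a given eigenvalue of $B$ are thus separated from the rest of the spectrum by a fixed gap. Their eigenspaces form a smooth subbundle $\mathcal V$ of fixed rank, with orthogonal projection $\Pi$.

We claim that the second fundamental form and the curvature of $\mathcal V$ are both $o(1)$. Let $F$ be a section of $\mathcal V$ which, on a given fibre, is a unit eigenfunction with eigenvalue $\alpha$. Let $F'$ run through an orthonormal eigenbasis of $\mathcal V^\perp$, with eigenvalues $\alpha'$. First order perturbation theory, the gap, and Bessel's inequality for the orthonormal fields $\nabla^yF'/\sqrt{\alpha'}$ give
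\[
\norm{(1-\Pi)v_iF}^2_{L^2}=\sum_{F'}\frac{\dot Q(F,F')^2}{(\alpha-\alpha')^2}\leq C\sum_{\alpha'>0}\frac{\dot Q(F,F')^2}{\alpha'}\leq C\norm{\dot g}^2_{L^2}\norm{\nabla^yF}^2_{L^\infty}=o(1).
\]
Up to terms quadratic in this, the curvature of $\mathcal V$ is $\Pi[v_1,v_2]\Pi$. Because $\omega_{SRF}$ is closed, $[v_1,v_2]$ is the vertical $\omega_y$-Hamiltonian vector field of $\pm2|y|^2q$. For unit vectors $F,F'\in\mathcal V$, the Poisson bracket with respect to $\omega_y$ satisfies $|\{F,F'\}|\leq C\ell^{-2}$. Also $\norm{q-\bar q}_{L^1}\leq C\ell^2w$, by Lemma \ref{qbound} and the vanishing of its mean. Hence
\[
|y|^2\Big|\int\{q,F\}F'd\mu_y\Big|=|y|^2\Big|\int(q-\bar q)\{F,F'\}d\mu_y\Big|\leq C|y|^2w=o(1),
\]
as claimed.

Define $F_j$ by parallel transport in $\mathcal V$ along the rays from $\log u=0$, starting from the chosen eigenfunctions on $X_\rho$. In this radial gauge the connection matrix is bounded by $R$ times the curvature. Items 1 and 2 follow.

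They imply that the $\mu_y$-integral of any monomial in the $F_j$ changes by $o(1)$ over the disc. Let $B'$ be a subsequential limit of some fibres over the disc. The $F_j$ subconverge to an eigenbasis $f_j'$ of $B'$, with the same eigenvalues and the same joint distribution as the $f_j$. Eigenfunctions separate points, so $(f_j)$ and $(f'_j)$ are homeomorphisms from $B$ and $B'$ onto the support of this distribution in $\R^{\mathbb N}$. The resulting map $B'\to B$ preserves the measure and the Dirichlet form. It is therefore an isometry, since on these spaces the Dirichlet form determines the distance \cite{AGS}. Finally, the Dirichlet energy of $\sum a_jF_j$ converges to that of $\sum a_jf_j$, and this gives the strong convergence of the gradient norms \cite{AH}.
\end{proof}

\subsection{Local product structure}

Let $\widetilde W\to W^*$ be the covering induced by $\widetilde C\to\C^*$, and $p:\widetilde W\to\widetilde C$ the projection. For nearby points of $\widetilde C$ we write $|p-p'|$ for the flat distance.

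\begin{prop}\label{localproduct}
There is a homeomorphism $(p,\beta):\widetilde W\to\widetilde C\times B$ which is a local isometry.
\end{prop}

\begin{proof}
Regard $B$ as a subset of $\R^{\mathbb N}$ by means of $(f_j)$, and write $F=(F_j)$. Passing to a subsequence, the pushforward of the measure on $X$ under $x\mapsto(x,F(x))$ converges to a measure $\nu$ on $\widetilde W\times B$. Its first marginal is the lift of $\mm$.

\emph{Step 1: the map $\beta$.} Let $z$ be a local isometric complex coordinate on $\widetilde C$. Consider functions
\begin{equation}\label{testfunctions}
\phi=\phi_0(z)+\sum a_jf_j,\qquad|\nabla\phi_0|^2+\Big\lVert\nabla\sum a_jf_j\Big\rVert^2_{L^\infty(B)}\leq1,
\end{equation}
where $\phi_0$ is real linear and the sum is finite. These functions compute the product distance. Indeed, the heat flow on $B$ preserves Lipschitz constants, and at positive times its eigenfunction expansion converges in the Lipschitz norm. So a distance function on $B$ is a uniform limit of $1$-Lipschitz finite sums $\sum a_jf_j$.

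Let $G=\sum a_jF_j$, and consider $\phi_t=\phi_0(z)+G$ on $X$. Its vertical gradient has norm at most $(1+\delta)|\nabla^yG|$. Writing $\xi=v+(\xi-v)$, its horizontal gradient has norm at most
\[
(1+o(1))h^{1/2}|\nabla\phi_0|+Ch^{1/2}(|v_1G|+|v_2G|)+C\delta|\nabla^yG| .
\]
By (\ref{nodistortion}) and Prop. \ref{eigenfunctions}, $(|\nabla\phi_t|-1)_+\to0$ in $L^1$. Apply the segment inequality to this function, on a small ball whose double lies over the domain of $z$, and pass to the limit. If $(x,b)$ and $(x',b')$ are in the support of $\nu$, with $x,x'$ in such a ball, we obtain $|\phi(p(x),b)-\phi(p(x'),b')|\leq d(x,x')$. Taking the supremum over (\ref{testfunctions}),
\begin{equation}\label{lowerbound}
|p(x)-p(x')|^2+d_B(b,b')^2\leq d(x,x')^2 .
\end{equation}
The support of $\nu$ projects onto $\widetilde W$, as $B$ is compact and $\mm$ has full support. By (\ref{lowerbound}) it is the graph of a map $\beta$, and $(p,\beta)$ is locally $1$-Lipschitz.

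\emph{Step 2: the inverse on almost every fibre.} By item 2 of Lemma \ref{averaged}, the measures $h\mu_y$ are Lipschitz in $y$ for the Wasserstein distance $W_1$. After passing to a subsequence they converge, for every $p\in\widetilde C$, to probability measures $\mm_p$ on the fibres of $\widetilde W$. These disintegrate $\mm$, and
\begin{equation}\label{wasserstein}
W_1(\mm_p,\mm_{p'})\leq|p-p'| .
\end{equation}
Along a further subsequence, almost every $p$ has the following properties. First, $\delta\to0$ and $h\to1$ in $L^2(\mu_y)$ on the fibre over $p$. Second, the distribution of $(x,F(x))$ under $\mu_y$ concentrates on the graph of $\beta$. Call such $p$ \emph{good}. On a good fibre, the segment inequality for $g_y$ gives
\[
\int_{X_y\times X_y}\big(d(x,x')-d_{g_y}(x,x')\big)_+\,d\mu_y\,d\mu_y\leq C\int_{X_y}\delta\,d\mu_y\to0 .
\]
Hence any limit of the distribution of $(x,F(x))$ is supported on the graph of a $1$-Lipschitz map $\iota_p$ from $B$ to the fibre of $W$ over $p$. It satisfies
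\[
\beta\circ\iota_p=\mathrm{id}_B,\qquad(\iota_p)_*\mu_B=\mm_p .
\]

\emph{Step 3: the horizontal directions.} Let $p,p'$ be nearby good points. By (\ref{lowerbound}), their fibres are at distance at least $|p-p'|$. By (\ref{wasserstein}), an optimal plan from $\mm_p$ to $\mm_{p'}$ then moves almost every point by exactly this distance. By (\ref{lowerbound}) again, it preserves $\beta$. Thus
\begin{equation}\label{horizontal}
d(\iota_p(b),\iota_{p'}(b))=|p-p'|
\end{equation}
for almost every $b$, and so for all $b$. Consequently the $\iota_p$ extend to a locally Lipschitz map $\iota:\widetilde C\times B\to\widetilde W$, which is a right inverse of $(p,\beta)$. Its image is closed and has full measure. So $\iota$ is surjective, and $(p,\beta)$ is a homeomorphism.

\emph{Step 4: the Pythagorean formula.} The real and imaginary parts of $z$ are harmonic functions on $X$. Their gradients are orthogonal and bounded, and by (\ref{nodistortion}) their norms tend to one in $L^2$. The Cheeger-Colding splitting theorem \cite{CC}, in the local form \cite[Thm. 3.4]{BNS}, shows that small balls in $\widetilde W$ are isometric to balls in a metric product whose first projection is $z$. By (\ref{horizontal}), the surfaces $\iota(\cdot,b)$ are the horizontal slices of this product. For nearby points,
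\[
d(\iota(p,b),\iota(p',b'))^2=|p-p'|^2+d(\iota(p,b),\iota(p,b'))^2\leq|p-p'|^2+d_B(b,b')^2 .
\]
This is the reverse of (\ref{lowerbound}).
\end{proof}

\subsection{The monodromy}

It remains to fill in the central fibre.

\begin{proof}[Proof of Theorem \ref{infinitethm}]
By Prop. \ref{localproduct}, the generator of the deck group of $\widetilde W\to W^*$ is a local isometry of $\widetilde C\times B$. It covers the rotation of $\widetilde C$ through the angle $2\pi c$, so it preserves the horizontal slices. It therefore acts on $B$ by an isometry $M$, and
\[
W^*=(\widetilde C\times B)/\Z .
\]

By (\ref{hdefinition}), the Dirichlet energy of a function $\zeta(u)$ on $X$ equals its Dirichlet energy on $\C$. Logarithmic cutoffs around $u=0$ thus have arbitrarily small energy. Applying Lemma \ref{convexity} and passing to the limit, we find that \emph{a dense set of pairs of points in $W^*$ are joined by a minimal geodesic of $W$ contained in $W^*$}. It follows that $d$ agrees on $W^*$ with the intrinsic distance. Hence $W$ is the completion of $(\widetilde C\times B)/\Z$.

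The same fact bounds the order of $M$. Let $J=\lfloor1/c\rfloor$, and suppose some $b\in B$ has $M^jb\neq b$ for $1\leq j\leq J$. Since $c(J+1)>1$, we can choose an angle $\vartheta$ with
\[
\pi<\vartheta<2\pi c(J+1)-\pi .
\]
Using geodesic polar coordinates on $\widetilde C$, let $x,x'\in W^*$ be the images of $(\epsilon,0,b)$ and $(\epsilon,\vartheta,b)$. Paths running close to the apex show that $d(x,x')\leq2\epsilon$. A minimal geodesic from $x$ to $x'$ inside $W^*$ would lift to a geodesic from $(\epsilon,0,b)$ to $(\epsilon,\vartheta+2\pi cj,M^jb)$ for some $j\in\Z$. For small $\epsilon$, its length excludes $1\leq|j|\leq J$. For the other values of $j$ we have $|\vartheta+2\pi cj|>\pi$, whereas a straight segment in $\widetilde C$ subtends an angle less than $\pi$. So there is no such geodesic. The argument applies to all pairs near $(x,x')$, contradicting the density above.

Thus $B$ is covered by the fixed point sets of $M,M^2,\ldots,M^J$, and one of these sets has nonempty interior. Geodesics in $B$ do not branch \cite{Deng}, so an isometry fixing a ball is the identity. Hence $M$ has finite order $N\leq1/c$. The quotient of $\widetilde C\times B$ by $N\Z$ is the product of $B$ with the punctured cone of angle $2\pi Nc$. Dividing by the remaining $\Z_N$ and completing, we obtain $W=(\C_{Nc}\times B)/\Z_N$.
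\end{proof}

\begin{thebibliography}{99}
\small

\bibitem{AGS} L. Ambrosio, N. Gigli, G. Savar\'e. Metric measure spaces with Riemannian Ricci curvature bounded from below. Duke Math. J. 163 (2014).

\bibitem{AH} L. Ambrosio, S. Honda. New stability results for sequences of metric measure spaces with uniform Ricci bounds from below. In: Measure theory in non-smooth spaces, De Gruyter, 2017.

\bibitem{BM} S. Bando, T. Mabuchi. Uniqueness of Einstein K\"ahler metrics modulo connected group actions. Adv. Stud. Pure Math. 10 (1987).

\bibitem{Birkar} C. Birkar. Existence of log canonical flips and a special LMMP. Publ. Math. IH\'ES 115 (2012).

\bibitem{BCHM} C. Birkar, P. Cascini, C. Hacon, J. McKernan. Existence of minimal models for varieties of log general type. J. Amer. Math. Soc. 23 (2010).

\bibitem{BJ} S. Boucksom, M. Jonsson. Tropical and non-Archimedean limits of degenerating families of volume forms. J. \'Ec. polytech. Math. 4 (2017).

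\bibitem{BCS} M. Braun, Y.-J. Choi, G. Schumacher. K\"ahler forms for families of Calabi-Yau manifolds. Publ. RIMS 56 (2020).

\bibitem{BNS} E. Bru\`e, A. Naber, D. Semola. Boundary regularity and stability for spaces with Ricci bounded below. Invent. Math. 228 (2022).

\bibitem{CC} J. Cheeger, T. Colding. Lower bounds on Ricci curvature and the almost rigidity of warped products. Ann. of Math. 144 (1996).

\bibitem{CC3} J. Cheeger, T. Colding. On the structure of spaces with Ricci curvature bounded below III. J. Differential Geom. 54 (2000).

\bibitem{CVZ} G. Chen, J. Viaclovsky, R. Zhang. Collapsing Ricci-flat metrics on elliptic K3 surfaces. Comm. Anal. Geom. 28 (2020).

\bibitem{Deng} Q. Deng. H\"older continuity of tangent cones and non-branching in RCD$(K,N)$ spaces. Geom. Topol. 29 (2025).

\bibitem{DGG} E. Di Nezza, V. Guedj, H. Guenancia. Families of singular K\"ahler-Einstein metrics. J. Eur. Math. Soc. 25 (2023).

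\bibitem{DS1} S. Donaldson, S. Sun. Gromov-Hausdorff limits of K\"ahler manifolds and algebraic geometry. Acta Math. 213 (2014).

\bibitem{DS2} S. Donaldson, S. Sun. Gromov-Hausdorff limits of K\"ahler manifolds and algebraic geometry II. J. Differential Geom. 107 (2017).

\bibitem{EGZ} P. Eyssidieux, V. Guedj, A. Zeriahi. Singular K\"ahler-Einstein metrics. J. Amer. Math. Soc. 22 (2009).

\bibitem{GS} P. Griffiths, W. Schmid. Locally homogeneous complex manifolds. Acta Math. 123 (1969).

\bibitem{GW} M. Gross, P. M. H. Wilson. Large complex structure limits of K3 surfaces. J. Differential Geom. 55 (2000).

\bibitem{GPSS} B. Guo, D. H. Phong, J. Song, J. Sturm. Diameter estimates in K\"ahler geometry. arXiv:2209.09428.

\bibitem{Hein} H.-J. Hein. Gravitational instantons from rational elliptic surfaces. J. Amer. Math. Soc. 25 (2012).

\bibitem{HT} H.-J. Hein, V. Tosatti. Smooth asymptotics for collapsing Calabi-Yau metrics. arXiv:2102.03978.

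\bibitem{KM} J. Koll\'ar, S. Mori. Birational geometry of algebraic varieties. Cambridge University Press, 1998.

\bibitem{KS} M. Kontsevich, Y. Soibelman. Affine structures and non-Archimedean analytic spaces. In: The unity of mathematics, Birkh\"auser, 2006.

\bibitem{LX} C. Li, C. Xu. Special test configuration and K-stability of Fano varieties. Ann. of Math. 180 (2014).

\bibitem{LS} P. Li, R. Schoen. $L^p$ and mean value properties of subharmonic functions on Riemannian manifolds. Acta Math. 153 (1984).

\bibitem{Li1} Y. Li. On collapsing Calabi-Yau fibrations. arXiv:1706.10250.

\bibitem{Li2} Y. Li. Collapsing Calabi-Yau fibrations and uniform diameter bounds. arXiv:2101.09787.

\bibitem{Ligluing} Y. Li. A gluing construction of collapsing Calabi-Yau metrics on K3 fibred 3-folds. Geom. Funct. Anal. 29 (2019).

\bibitem{LiSkoda} Y. Li. Uniform Skoda integrability and Calabi-Yau degeneration. Anal. PDE 17 (2024).

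\bibitem{LiSYZ} Y. Li. Valuative independence and metric SYZ conjecture. arXiv:2605.00516.

\bibitem{LT} Y. Li, V. Tosatti. Diameter bounds for degenerating Calabi-Yau metrics. J. Differential Geom. 127 (2024).

\bibitem{MN} M. Musta\c{t}\u{a}, J. Nicaise. Weight functions on non-Archimedean analytic spaces and the Kontsevich-Soibelman skeleton. Algebr. Geom. 2 (2015).

\bibitem{OO} Y. Odaka, Y. Oshima. Collapsing K3 surfaces, tropical geometry and moduli compactifications of Satake, Morgan-Shalen type. MSJ Memoirs 40 (2021).

\bibitem{RZ} X. Rong, Y. Zhang. Continuity of extremal transitions and flops for Calabi-Yau manifolds. With an appendix by M. Gross. J. Differential Geom. 89 (2011).

\bibitem{Schumacher} G. Schumacher. Positivity of relative canonical bundles and applications. Invent. Math. 190 (2012).

\bibitem{STZ} J. Song, G. Tian, Z. Zhang. Collapsing behavior of Ricci-flat K\"ahler metrics and long time solutions of the K\"ahler-Ricci flow. arXiv:1904.08345.

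\bibitem{Sz} G. Sz\'ekelyhidi. Gromov-Hausdorff limits of collapsing Calabi-Yau fibrations. arXiv:2505.14939.

\bibitem{Takayama} S. Takayama. On moderate degenerations of polarized Ricci-flat K\"ahler manifolds. J. Math. Sci. Univ. Tokyo 22 (2015).

\bibitem{To} V. Tosatti. Adiabatic limits of Ricci-flat K\"ahler metrics. J. Differential Geom. 84 (2010).

\bibitem{TWY} V. Tosatti, B. Weinkove, X. Yang. The K\"ahler-Ricci flow, Ricci-flat metrics and collapsing limits. Amer. J. Math. 140 (2018).

\bibitem{Wang} C.-L. Wang. On the incompleteness of the Weil-Petersson metric along degenerations of Calabi-Yau manifolds. Math. Res. Lett. 4 (1997).

\end{thebibliography}
\end{document}
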